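\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lift}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\title{Fault-tolerant computation via high-dimensional expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code with sparse constraints can preserve data indefinitely against an adversary who corrupts a constant fraction of the memory at every time step. We show that one can also compute on the data under the same attack, at almost no cost in space.

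For every $\eps>0$ there is $\gamma>0$ such that every parallel program on $n$ bits can be simulated on $(1+\eps)n$ bits, with slowdown $O(\log^3 n)$, while an adversary flips any $\gamma n$ bits after each step. The simulation is explicit, uses two-bit gates on a fixed graph of bounded degree, and has no protected wires. To our knowledge, no earlier scheme for general circuits tolerated a constant fraction of adversarial faults per step, even with polynomial overhead. As a consequence, a bounded-degree network in which an $\alpha$ fraction of the processors is overwritten in every round can compute at any rate below $1-2\alpha$. This matches the Singleton bound for storage alone.

Our codes are Tanner codes on a coset complex, with lifted Reed--Solomon codes as base codes. The difficulty is to return to the original code after a multiplication without ever passing through an unprotected state. We alternate between codes that are invariant under left and under right multiplication in a group, so that each code protects the data while the other is being encoded. The group is a $2$-group, and nilpotence in its group algebra makes these encoders fast.
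\end{abstract}

\section{Introduction}\label{sec:intro}

Reed--Muller codes owe their place in complexity theory to two features: their constraints are local, and one can compute on their codewords without decoding them. The price is a vanishing rate. Dikstein, Dinur, Harsha and Ron-Zewi~\cite{DDHR20} proposed to recover the rate by moving the constraints from the dense Grassmannian to a high-dimensional expander of bounded degree. Much of this program has since been carried out. There are locally testable codes of constant rate, distance and locality~\cite{DELLM22,PK22}. There are now such codes that support multiplication~\cite{Li26,GJ26}, and they give PCPs of length $O(n\log n)$~\cite{GJ26}.

These results concern checking a computation that someone has already performed. This paper is about performing it, on a device that is as unreliable as the proof in a PCP: a constant fraction of its bits is chosen by an adversary, anew at every step. Computing with faulty components is a problem that goes back to von Neumann~\cite{vN56}. G\'al and Szegedy~\cite{GS95} introduced the adversarial version and noticed its connection to PCPs. We solve this version for general circuits, in the usual model where the input and the output are encoded~\cite{Spi96}.

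\paragraph{Programs and faults.}
A \emph{program} acts on a set of wires, each holding one bit. In one \emph{step} it applies arbitrary functions $\bits\to\bits$ or $\bits^2\to\bits^2$, called gates, to disjoint wires or pairs of wires. Gates need not be invertible. A layered circuit of width $w$ and depth $D$, with bounded fan-in and fan-out, is a program on $O(w)$ wires with $O(D)$ steps. Conversely, every program is such a circuit.

After each step, an all-knowing adversary flips $\gamma n$ wires of its choice. A fixed bit of an unencoded input cannot survive this, so the input and the output are represented in an error-correcting code. The code must not depend on the program, since otherwise the encoder could do the computing.

\paragraph{Tanner codes.}
Storage in this model is well understood. A Tanner code on an expander can be \emph{self-corrected}: one round of local decoding halves the number of errors~\cite{SS96,Zem01}. Repeating such rounds keeps the memory close to its codeword forever. Two codewords can also be added, because the sum is again a codeword and each error stays in its place.

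Multiplication is different. At best, the pointwise product of two codewords lies in a larger code, and it must be brought back to the original one before the next multiplication. This re-encoding is a global operation that takes many steps. The adversary can overwrite the whole machine in $O(1/\gamma)$ steps, so the data must lie in a self-correcting code of linear distance at \emph{every} stage of the re-encoding. The intermediate values of ordinary encoding circuits have no such protection.

\paragraph{Multiplicative code systems.}
The structure that solves this problem consists of three self-correcting codes $A,B,C$, all invariant under a $2$-group $G$. The product of a word of $A$ and a word of $B$ lies in $C$. In addition, $A$ and $B$ are encoded by iterating a sparse nilpotent matrix over the group algebra of $G$. We call this a \emph{multiplicative code system}, or MCS (Definition~\ref{def:mcs}). We show that every MCS gives a fault-tolerant computer, and we construct an MCS of rate close to $1$ from a high-dimensional expander.

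\paragraph{Main Result.}
Throughout, $\dist$ counts the bits on which two strings differ.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $\beta,\gamma>0$ such that the following holds for all sufficiently large $n$. There are
\begin{itemize}
\item a systematic linear code $\Enc\colon\bits^n\to\bits^N$ with $N\le(1+\eps)n$, decodable from $\beta n$ errors in polynomial time, and
\item a graph of bounded degree on $N$ wires,
\end{itemize}
such that every $T$-step program $\Pi$ on $n$ wires has a simulation $\widetilde\Pi$ on these $N$ wires with the following properties.
\begin{enumerate}
\item $\widetilde\Pi$ has $O(T\log^3 n)$ steps, and each of its two-bit gates acts on an edge of the graph.
\item Suppose that $\widetilde\Pi$ starts within distance $\beta n$ of $\Enc(x)$, and that any $\gamma n$ or fewer wires are flipped after each step. Then it ends within distance $\beta n$ of $\Enc(\Pi(x))$.
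\end{enumerate}
The code, the graph and $\widetilde\Pi$ can be constructed in deterministic time $\mathrm{poly}(n,T)$.
\end{theorem}

The number of steps $T$ is unrestricted. The theorem also covers independent random faults of a small constant probability, with failure probability $Te^{-\Omega(n)}$. If the goal is a single output bit, $\Pi$ can copy it to all $n$ wires. Since the code is systematic, all but $\beta n$ of the corresponding physical wires then show the answer.

The fraction $\gamma$ is small because the gates are small. With processors of larger constant size, we obtain the exact tradeoff between noise and rate. A \emph{network} is a graph of $m$ processors, each holding $b$ bits. In each round every processor replaces its value by a prescribed function of the values held by itself and its neighbors.

\begin{theorem}\label{thm:network}
For every $\alpha<1/2$ and $\eps>0$ there are constants $b,d$ such that, for all sufficiently large $n$, there is a network of degree at most $d$ with
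\[ n\ \ge\ (1-2\alpha-\eps)\,mb \]
that simulates every $T$-step program on $n$ wires in $O(T\log^3 n)$ rounds. The simulation is correct even if any $\alpha m$ processors are overwritten at the start and after every round. The encoding and decoding maps do not depend on the program.
\end{theorem}

By the Singleton bound, a network that merely stores $n$ bits through one such attack must have $n\le(m-2\lfloor\alpha m\rfloor)b$. In this model, therefore, computation is possible at the same asymptotic rate as storage.

\paragraph{Overview of proof.}
Call a state of the machine \emph{valid} if it consists of a constant number of codewords of self-correcting codes. Suppose that a computation goes through valid states only, and that each transition is a local map, in which every bit affects $O(1)$ bits. Then the computation is easily made fault tolerant. A transition multiplies the number of errors by a constant, and a few rounds of self-correction undo this. The task is to find such a path of valid states for every program.

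We store data in \emph{registers}, which are functions on $G$, viewed as elements of the group algebra $R=\F[G]$. A $G$-invariant code is closed under multiplication by $R$ on the left, and its encoder multiplies by a fixed vector on the right: $f\mapsto f\xi$. The mirror image $M$ of such a code is closed under multiplication on the right, and its encoder is $f\mapsto\zeta f$. We keep the memory in $M$. The whole scheme rests on the identity
\[ (\zeta f)\,\xi\;=\;\zeta\,(f\xi). \]
Here $\zeta$ is a column and $\xi$ is a row, so both sides are a matrix of constant size over $R$. Its columns are words of $M$, and its rows are words of the left-invariant code. We can build the matrix from $\zeta f$ by right multiplications, and every intermediate column stays in $M$. We can then keep just one row, $f\xi$. In the other direction, left multiplications take us from a row back to a column, and every intermediate row stays in the left-invariant code. To multiply two registers, we pass from $M$ to $A$ and $B$, multiply pointwise to get a word of $C$, and pass from $C$ back to $M$.

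The vectors $\xi$ and $\zeta$ are dense, so multiplying by them term by term would take about $|G|$ steps. This is why we use a $2$-group. In characteristic two, the augmentation ideal of $R$ is nilpotent, and for our groups its $O(\log^2|G|)$-th power vanishes. A sparse linear system that is invertible modulo this ideal is then solved \emph{exactly} by $O(\log^2|G|)$ sparse iterations. This accounts for two of the three logarithms in the slowdown. The third comes from routing.

It remains to construct the codes. Their coordinates are the top faces of a three-dimensional coset complex. The faces around certain edges form a grid. On such a grid a word of $A$ is a polynomial in one direction and is constant in the other, and a word of $B$ is the reverse. Their product is therefore a word of a tensor code, which has constant distance even though both factors have high rate.

\paragraph{Relation to previous work.}
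For independent random faults, von Neumann's method~\cite{vN56} has logarithmic overhead. Taylor~\cite{Tay68} showed that storage is possible at constant rate. Spielman~\cite{Spi96} showed that general computation on encoded data is possible with polylogarithmic overhead in both space and time, and with a very small failure probability. Theorem~\ref{thm:main} brings the space overhead down to $1+\eps$ and allows worst-case faults.

For a constant fraction of adversarial faults in each layer, G\'al and Szegedy~\cite{GS95} showed how to compute a loose version of every symmetric function. Anshu, Breuckmann, Golowich, Nguyen and Vazirani~\cite{ABGNV26} recently studied adversarial fault tolerance for general classical circuits. From a fault-detecting scheme they derive PCPs of length $s^{1+\eps}$, with an inverse-polylogarithmic gap, for circuits of size $s$. We know of no earlier scheme for general circuits that tolerates a constant fraction of faults in every step with polynomial overhead.

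Several ideas in our construction come from recent work on codes. The complex is a variant of that of Kaufman and Oppenheim~\cite{KO18}, and Dinur, Liu and Zhang~\cite{DLZ23} were the first to put Reed--Solomon constraints on such complexes. The way our codes multiply is due to Li~\cite{Li26}: the two factors depend on complementary local coordinates, and lifted codes~\cite{GKS13} on bounded blocks supply the rate. Li uses triangles over a matrix algebra and proves local testability. We need a different property, fast systematic encoding, and we give a self-contained construction that has it.

Commuting left and right actions are the basis of~\cite{DELLM22,PK22}. Gay and Jeronimo~\cite{GJ26} treat invariant codes as modules over a group algebra that are systematic on a free orbit. They apply the encoder of the mirror-image code to a codeword in order to build a certificate in their PCP. Our contributions are to use the two sides to protect each other throughout a computation, and to use nilpotence to make every encoder a short sequence of sparse steps. Theorem~\ref{thm:network} follows from Theorem~\ref{thm:main} by the distance amplification of Alon, Edmonds and Luby~\cite{AEL95}.

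\paragraph{Further Discussion and Future Work.}
We have not optimized the constants, and we do not know the best possible slowdown. As in other circuit models, the gates of $\widetilde\Pi$ depend on the step. It would be interesting to obtain a self-timed machine that keeps its program in the faulty memory.

Two larger questions remain open. Our result does not shorten PCPs, and linear length with a constant number of queries remains out of reach. Our scheme is also classical. A quantum analogue would bear on the approach to the quantum PCP conjecture in~\cite{ABN24}. The good quantum codes of~\cite{PK22} already use up both the left and the right action, so a new source of symmetry seems to be needed.

\section{Preliminaries}\label{sec:prelim}

Let $\F$ be a field with $q=2^s$ elements. A symbol of $\F$ is stored as $s$ bits, using a fixed basis over $\F_2$. Our objects come in families indexed by a finite group $G$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $G$, but they may depend on $q$.

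\subsection{Local Maps}

A map between bit strings is \emph{local} if each output bit depends on $O(1)$ input bits and each input bit affects $O(1)$ output bits.

\begin{fact}\label{fact:local}
A local map with $m$ input and output bits can be executed in $O(1)$ steps, using $O(m)$ scratch wires whose initial contents are irrelevant. The result can be placed on any prescribed wires. The positions of the gates depend only on the wires involved and on which inputs each output reads.
\end{fact}

\begin{proof}
Give each output bit $O(1)$ private scratch wires. Copy to them the input bits that it reads. This takes $O(1)$ steps, by edge coloring a graph of bounded degree. Evaluate the output bit by a universal circuit of constant size, and copy it to its destination.
\end{proof}

Since the gates of a step are disjoint, flipping one wire changes at most $2^\tau$ wires $\tau$ steps later.

\subsection{Tanner Codes and Self-Correction}

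\begin{definition}[Corrector]
A \emph{corrector of radius $\rho$} for a code $Z$ is a local map $\Phi$ such that $\dist(\Phi(x),z)\le\dist(x,z)/2$ whenever $z\in Z$ and $\dist(x,z)\le\rho$.
\end{definition}

Let $\Gamma$ be a finite set with two partitions into parts of equal size $O(1)$. We call the parts \emph{panels} of the first and second kind. The partitions are \emph{$\lambda$-mixing} if
\[ |Y\cap Y'|/|\Gamma|\ \le\ \mu\mu'+\lambda\sqrt{\mu\mu'} \]
whenever $Y$ is a union of panels of the first kind with density $\mu$, and $Y'$ is a union of panels of the second kind with density $\mu'$. Given a base code on each panel, the Tanner code consists of the words in $\F^\Gamma$ whose restriction to every panel lies in its base code.

\begin{lemma}[\cite{SS96,Zem01}]\label{lem:zemor}
Suppose that the partitions are $\lambda$-mixing, that every base code has relative distance at least $\delta_0$, and that $\lambda^2\le\delta_0^3/64$. Then some local map halves the number of wrong symbols in any word that differs from a word of the Tanner code in at most a $\delta_0^2/8$ fraction of its symbols.
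\end{lemma}

\begin{proof}
Decode every panel of the first kind to a nearest word of its base code. Then do the same for the second kind. Let $\nu\le\delta_0^2/8$ be the initial fraction of errors. After the first pass, the errors lie in the union $Y$ of the panels of the first kind in which at least a $\delta_0/2$ fraction of the symbols was wrong. Its density is $\mu\le2\nu/\delta_0\le\delta_0/4$.

After the second pass, the errors lie in the union $Y'$ of the panels of the second kind that have at least a $\delta_0/2$ fraction of their points in $Y$. Its density satisfies $\delta_0\mu'/2\le\mu\mu'+\lambda\sqrt{\mu\mu'}$. Hence $\mu'\le16\lambda^2\mu/\delta_0^2\le32\lambda^2\nu/\delta_0^3\le\nu/2$.
\end{proof}

Repeating this map $O(1)$ times gives a corrector of radius $\Omega(|\Gamma|)$, with errors counted in bits.

\subsection{Lifted Codes}

For $\delta>0$, let $\Lift_\delta$ be the space of functions $\F^3\to\F$ whose restriction to every affine line has degree less than $(1-\delta)q$. It is invariant under invertible affine maps of $\F^3$.

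\begin{lemma}[Guo, Kopparty and Sudan~\cite{GKS13}]\label{lem:lift}
For every $\eta>0$ there is $\delta>0$ such that $\dim\Lift_\delta\ge(1-\eta)q^3$ for every sufficiently large power of two $q$.
\end{lemma}

\begin{proof}
Choose $c$ with $(1-2^{-9})^c\le\eta$ and put $\delta=2^{-3c}$. Split the top $3c$ of the $s$ binary positions into $c$ consecutive triples. Consider a monomial with exponents $e_1,e_2,e_3<q$. For all but an $\eta$ fraction of the monomials, there is a triple of positions $j,j+1,j+2$ in which all three exponents have zero digits. We show that such a monomial lies in $\Lift_\delta$.

By Lucas' theorem, its restriction to a line is a combination of powers $z^{f_1+f_2+f_3}$, where the digits of $f_i$ are dominated by those of $e_i$. Write $f_1+f_2+f_3=f+2^{j+3}h+qw$, with $f\le3(2^j-1)$, $h<q/2^{j+3}$ and $w\le2$. Since $z^q=z$ on $\F$, the exponent can be replaced by $f+w+2^{j+3}h$. This is less than $q-2^{j+2}\le(1-\delta)q$.
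\end{proof}

\subsection{Group Algebras}

Let $R=\F[G]$. We identify $f=\sum_g f(g)g\in R$ with a function on $G$. Juxtaposition denotes the product in $R$, and $\odot$ denotes the pointwise product. The \emph{augmentation} of $f$ is $\bar f=\sum_gf(g)$. It is a ring homomorphism, and its kernel $I$ is spanned by the elements $g-1$.

A matrix over $R$ is \emph{sparse} if it has $O(1)$ rows and columns and each entry has $O(1)$ nonzero coefficients. Multiplication by a sparse matrix, on either side, is a local map. We write $H^*$ for the matrix obtained by transposing $H$ and replacing each group element by its inverse. Then $(HH')^*=H'^*H^*$.

A \emph{left code} is a set $Z\subseteq R^E$ of row vectors, with $|E|=O(1)$, that is closed under addition and under left multiplication by $R$.

Suppose that $G$ acts freely on the left on a set $\Omega$, with set of orbits $E$. A choice of representatives $\omega_e$ identifies $\F^\Omega$ with $R^E$, by $x_e(g)=x(g\omega_e)$. A $G$-invariant subspace becomes a left code. A local $G$-equivariant linear map between two such spaces becomes $x\mapsto xH$ for a sparse matrix $H$. The matrix $\bar H$ of augmentations describes the same map with each orbit collapsed to a point.

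\subsection{Routing}

\begin{lemma}[Bene\v{s}~\cite{Ben65}]\label{lem:benes}
Let $|G|=2^m$. Any permutation of the entries of a vector $u\in\F^G$ can be carried out by at most $2m$ operations of the following form: for one fixed $g\in G$, replace each entry $u(x)$ by a prescribed one of $u(x)$, $u(xg)$, $u(xg^{-1})$.
\end{lemma}

\begin{proof}
Take subgroups $G=G_0>G_1>\dots>G_m=1$, each of index two in the previous one, and take $g_i\in G_{i-1}\setminus G_i$. Each left coset of $G_{i-1}$ consists of two cosets of $G_i$. Match these two halves by $x\mapsto xg_i$.

Fix a permutation of the coset. Draw an edge from the matched pair where an entry starts to the matched pair where it must end. The result is a $2$-regular bipartite multigraph, so it is a union of two perfect matchings. Send the entries of one matching through the first half, and those of the other through the second half. This writes the permutation as a layer of swaps within pairs, a permutation of each half, and another layer of swaps. Recurse on all the halves in parallel.
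\end{proof}

\section{Multiplicative Code Systems}\label{sec:mcs}

\begin{definition}[Multiplicative Code System (MCS)]\label{def:mcs}
Let $G$ be a $2$-group. An \emph{$(\eta,\ell)$-MCS} over $G$ consists of three left codes $A\subseteq R^{E_A}$, $B\subseteq R^{E_B}$ and $C\subseteq R^{E_C}$, each with a distinguished index called $o$, such that the following hold.
\begin{enumerate}
\item \emph{Self-correction:} Each of the three codes has a corrector of radius $\Omega(|G|)$.
\item \emph{Multiplication:} There is a local map $\mult$ such that, for all $a\in A$ and $b\in B$, we have $\mult(a,b)\in C$ and $\mult(a,b)_o=a_o\odot b_o$.
\item \emph{Nilpotent encoding:} For each $Z\in\{A,B\}$ there is a partition $E_Z=J\sqcup S$ with $o\in J$ and $|S|\le\eta|E_Z|$, and there are sparse matrices $L\in R^{J\times S}$ and $Q\in R^{S\times S}$, such that $Q^\ell=0$ and
\[ Z=\{(u,y)\in R^J\times R^S\ :\ y=uL+yQ\}. \]
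\item \emph{Generators:} There are $O(1)$ elements of $G$ such that every element of $G$ is a product of at most $\ell$ of them.
\end{enumerate}
\end{definition}

In item 3, each $u$ has exactly one completion, namely $y=uL(1+Q+\dots+Q^{\ell-1})$. So $Z$ is systematic on $J$ and has rate at least $1-\eta$. The completion is reached from $y=0$ by $\ell$ iterations of $y\leftarrow uL+yQ$.

\begin{theorem}\label{thm:mcs}
For every $0<\eta<1$ there are a field $\F$ and $2$-groups $G_r$, for $r\ge8$, with $r=O(\log|G_r|)$ and $|G_{r+1}|\le q^4|G_r|$, such that each $G_r$ carries an $(\eta,O(r^2))$-MCS. The index sets and their partitions do not depend on $r$. The system can be constructed in time polynomial in $|G_r|$.
\end{theorem}

\subsection{Systems coming from a Coset Complex}

This subsection proves Theorem~\ref{thm:mcs}. Let $\delta$ be given by Lemma~\ref{lem:lift} for $\eta/2$, and write $\Lift=\Lift_\delta$. Take $q$ large enough for that lemma, and also so that $289/q\le\delta^6/64$.

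\paragraph{The group.}
We work with $4\times4$ matrices over $\F[t]/(t^r)$, with indices taken modulo $4$. Let $e_{i,j}$ denote the matrix units, and put
\[ x_i(z)=1+zt\,e_{i,i+1},\qquad X_i=\{x_i(z):z\in\F\},\qquad \Gamma=\Gamma_r=\langle X_1,X_2,X_3,X_4\rangle. \]
Each $X_i$ is a copy of the additive group of $\F$, and $X_i$ commutes with $X_{i+2}$. Two consecutive subgroups generate a copy of the group of $3\times3$ upper unitriangular matrices over $\F$. Three consecutive subgroups generate a copy of the $4\times4$ upper unitriangular group, in which the entries on the $j$-th superdiagonal carry a factor $t^j$. The cosets of the four subgroups of the last type are the vertices of the coset complex. We will work directly with the group.

Let $G=G_r$ be the kernel of reduction modulo $t^4$. It is a normal subgroup of $\Gamma$, and the quotient $\Gamma_4$ does not depend on $r$. The subgroup $G$ meets each $\langle X_i,X_{i+1},X_{i+2}\rangle$ trivially.

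The \emph{panels} of the first kind are the cosets $hX_1X_3$, and those of the second kind are the cosets $hX_2X_4$, for $h\in\Gamma$. Each panel is a $q\times q$ grid.

\begin{lemma}\label{lem:group}
The group $G$ is a $2$-group, and the following hold.
\begin{enumerate}
\item[(a)] $r=O(\log|G_r|)$ and $|G_{r+1}|\le q^4|G_r|$.
\item[(b)] The augmentation ideal satisfies $I^{2sr^2+1}=0$.
\item[(c)] The two partitions of $\Gamma$ into panels are $(17/\sqrt q)$-mixing.
\item[(d)] There are $O(1)$ elements of $G$ such that every element of $G$ is a product of $O(r)$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the $\F$-span of the matrices $t^je_{i,i+j}$ with $1\le j<r$. It is a nilpotent algebra, graded by $j$. The group $\Gamma$ lies in the $2$-group $1+\mathfrak m$.

(a) The reduction $\Gamma_{r+1}\to\Gamma_r$ is onto, and its kernel has at most $q^4$ elements. We claim that $1+t^je_{i,i+j}\in\Gamma$ for all $i$ whenever $4\nmid j$. Indeed, such a $j>1$ is a sum $j_1+j_2$ of positive integers not divisible by $4$, and the element is a commutator of the corresponding elements for $j_1$ and $j_2$. So the kernel is nontrivial whenever $4\nmid r$. This proves (a).

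(b) This is a case of Jennings' theorem~\cite{Jen41}, and we give a direct argument. Choose a homogeneous $\F_2$-basis of $\mathfrak m$, and give weight $j$ to each of the $4s$ coordinates of degree $j$. Every function $1+\mathfrak m\to\F$ is a multilinear polynomial in these coordinates. The weight of any monomial is at most $2sr^2$.

Let $G$ act on these functions by right translation. We have $(1+y)(1+y')=1+y+y'+yy'$. So translation adds to each coordinate a constant and a combination of coordinates of smaller weight. It follows that $g-1$ kills the constants and lowers the maximum weight of every other polynomial. Hence any product of $2sr^2+1$ elements of the form $g-1$ acts as zero. The action of $R$ is faithful, as one sees by applying it to the indicator function of the identity. So such a product is zero.

(c) We use the standard method of angles between subgroups~\cite{DJ02,Kas11}. Let $P_i$ be the orthogonal projection on real functions on $\Gamma$ that averages over the cosets $hX_i$. Put $P_i'=1-P_i$ and $\theta=q^{-1/2}$. For $i\ne j$, let $P_{ij}$ average over the cosets of $\langle X_i,X_j\rangle$. We claim that
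\begin{equation}\label{eq:angle}
\|P_iP_j-P_{ij}\|\le\theta .
\end{equation}
If $j=i+2$, the left side is zero. If $i,j$ are consecutive, consider one coset of $\langle X_i,X_j\rangle$. The cosets of $X_i$ and $X_j$ inside it intersect like the points and the non-vertical lines of $\F^2$. This incidence graph has normalized second singular value $\theta$, which proves \eqref{eq:angle}.

Two consequences follow. First, $\|P_iP_j-P_jP_i\|\le2\theta$. Second,
\[ P_i'P_j'+P_j'P_i'\ \succeq\ -\theta(P_i'+P_j'). \]
To see the latter, split the space into invariant subspaces of dimension at most two, by Jordan's lemma. Where the two projections commute, the inequality is clear. On each remaining plane, $P_i'+P_j'$ has eigenvalues $1\pm c$ with $0\le c\le\theta$, and the left side equals $(P_i'+P_j')^2-(P_i'+P_j')$.

Let $\Delta=\sum_iP_i'$. Summing over pairs gives $\Delta^2\succeq(1-3\theta)\Delta$. The kernel of $\Delta$ consists of the constants, because the $X_i$ generate $\Gamma$. So $\Delta\succeq1-3\theta\ge1/2$ on the functions of mean zero.

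Now let $\Lambda=P_1P_3P_2P_4$. In the product $P_i'\Lambda$, move $P_i'$ past at most three factors until it meets $P_i$. This gives $\|P_i'\Lambda\|\le6\theta$. For a unit vector $v$ of mean zero we get
\[ \tfrac12\|\Lambda v\|^2\ \le\ \langle\Delta\Lambda v,\Lambda v\rangle\ =\ \sum_i\|P_i'\Lambda v\|^2\ \le\ 144\,\theta^2 . \]
Hence $\|\Lambda v\|\le17\theta$. The operators $P_1P_3$ and $P_2P_4$ average over the two kinds of panels. So $|Y\cap Y'|=\langle\mathbf 1_Y,\Lambda\mathbf 1_{Y'}\rangle$, and (c) follows.

(d) By the bound on $\Lambda$, all entries of $\Lambda^j$ are positive for some $j=O(\log|\Gamma|)=O(r)$. So every element of $\Gamma$ is a product of $O(r)$ elements of $\bigcup_iX_i$. Fix representatives for the $O(1)$ cosets of $G$, including the identity. A product of this kind that lies in $G$ can be rewritten as a product of the same length in the Schreier generators $\tau x\tau'^{-1}\in G$. Here $\tau,\tau'$ are representatives and $x\in\bigcup_iX_i$.
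\end{proof}

\paragraph{The code $A$.}
Put
\[ K=\langle X_3,X_4\rangle,\qquad U_1=\langle X_1,K\rangle,\qquad U_2=\langle X_2,K\rangle,\qquad \Omega=\Gamma/K . \]
For $i\in\{1,2\}$, the sets $hU_i/K$ partition $\Omega$. We call them the \emph{$i$-blocks}.

Each block is an affine space. Indeed, $U_i$ is a $4\times4$ unitriangular group in which $K$ is a corner $3\times3$ subgroup. So $U_i=V_i\rtimes K$, where $V_i\cong\F^3$ is the last column for $i=1$ and the first row for $i=2$. The group $K$ acts linearly on $V_i$, and $X_i$ is a one-dimensional subspace of $V_i$. We identify the block $hU_i/K$ with $V_i$ by $v\mapsto hvK$. Replacing $h$ by another element of $hU_i$ changes the identification by an affine map.

It follows that the code $\Lift$ is well defined on each block, and that these codes are permuted by left multiplication by $\Gamma$. It also follows that, for every $h\in\Gamma$, the map $z\mapsto hx_i(z)K$ parametrizes an affine line in an $i$-block.

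The group $G$ acts freely on $\Omega$ and on the set of $i$-blocks. Let $E=E_A=G\backslash\Omega$. This is the set $\Omega$ for $r=4$, and each block of $\Omega$ maps bijectively onto a block of $E$. Let $o\in E$ be the orbit of $K$, represented by $K$ itself.

Given nonzero scalars $D\colon E\to\F\setminus\{0\}$, viewed as a $G$-invariant function on $\Omega$, define
\[ A=\{a\in\F^\Omega\ :\ D\odot a\text{ lies in }\Lift\text{ on every $1$-block, and }a\text{ lies in }\Lift\text{ on every $2$-block}\}. \]
This is a left code in $R^E$. The purpose of the scalars is to make its constraints independent modulo $I$.

\begin{lemma}\label{lem:systematic}
There is a choice of $D$, independent of $r$, for which $A$ satisfies item 3 of Definition~\ref{def:mcs} with $\ell=2sr^2+1$.
\end{lemma}

\begin{proof}
Write $\dim\Lift=(1-\rho)q^3$, so that $\rho\le\eta/2$. Choose a parity-check matrix of full rank on one block from each $G$-orbit of blocks, and transport it to the other blocks by $G$. We obtain sparse matrices $H_1,H_2$, each with $|E|$ rows and $\rho|E|$ columns, such that
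\[ A=\{a:aH=0\},\qquad H=(DH_1\mid H_2). \]
Here $D$ is viewed as a diagonal matrix. The matrix $\bar H_i$ is a parity-check matrix of full rank for the code on $E$ that imposes $\Lift$ on every $i$-block.

The rows of $\bar H_i$ define a matroid on $E$ of rank $\rho|E|$. Let $\rk_i$ be its rank function. This matroid is invariant under the transitive action of $\Gamma/G$ on $E$. A random translate of a basis meets a set $Y\subseteq E$ in $\rho|Y|$ elements on average, so $\rk_i(Y)\ge\rho|Y|$. Since $2\rho\le1$, every $Y$ satisfies
\[ \rk_1(Y)+\rk_2(Y)+|E\setminus Y|\ \ge\ 2\rho|E|\ =\ \rk_1(E)+\rk_2(E). \]
The matroid union theorem~\cite[Chapter 42]{Sch03} says that this is exactly the condition for the two matroids to have disjoint bases $S_1,S_2$. Their union $S$ has size $2\rho|E|\le\eta|E|<|E|$. After translating both bases by the same group element, we may assume that $o\notin S$. Put $J=E\setminus S$.

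Let $H_S$ and $H_J$ consist of the rows of $H$ indexed by $S$ and by $J$. The determinant of the square matrix $\bar H_S$ is a multilinear polynomial in the scalars $D_e$. By the Laplace expansion, the coefficient of $\prod_{e\in S_1}D_e$ is, up to sign, the product of the minor of $\bar H_1$ on $S_1$ and the minor of $\bar H_2$ on $S_2$. This is nonzero. Since $\F$ has at least two nonzero elements, there is a choice of nonzero scalars for which $\bar H_S$ is invertible.

Multiply $H$ on the right by the inverse of $\bar H_S$. The new matrix is sparse and defines the same code. Now $H_S=1+Q$, where all entries of $Q$ lie in $I$. So $Q^\ell=0$ by Lemma~\ref{lem:group}(b). In characteristic two, the equation $(u,y)H=0$ reads $y=uH_J+yQ$, and we take $L=H_J$.
\end{proof}

\paragraph{The codes $B$ and $C$.}
Construct $B$ in the same way, with all indices shifted by $2$. Its words are functions on $\Gamma/K'$, where $K'=\langle X_1,X_2\rangle$. We view the words of $A$ and $B$ as functions on $\Gamma$ that are constant on the cosets of $K$ and of $K'$, respectively.

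Consider a panel $\{hx_1(z)x_3(z'):z,z'\in\F\}$. Since $X_3\subseteq K$, a word $a\in A$ does not depend on $z'$. As a function of $z$, it equals $D(hx_1(z))^{-1}$ times a polynomial of degree less than $(1-\delta)q$. Since $X_1$ commutes with $X_3$ and lies in $K'$, a word $b\in B$ does not depend on $z$. As a function of $z'$, it is a scaled polynomial of the same kind.

The same holds on a panel $hX_2X_4$, with no scalars. So on every panel, $a$ and $b$ each lie in a fixed code of relative distance at least $\delta$. Their pointwise product lies in the tensor product of two scaled Reed--Solomon codes, which has relative distance at least $\delta^2$.

Let $C\subseteq\F^\Gamma$ be the Tanner code with these tensor products as base codes. It is $G$-invariant because the scalars are. So it is a left code with $E_C=G\backslash\Gamma$. Let $o\in E_C$ be the orbit of the identity, represented by the identity.

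\begin{proof}[Proof of Theorem~\ref{thm:mcs}]
We check the four items of Definition~\ref{def:mcs}. By Lemma~\ref{lem:group}(c) and the choice of $q$, Lemma~\ref{lem:zemor} applies with $\delta_0=\delta^2$. This gives a corrector for $C$.

To correct a word near $A$, first view it as a function on $\Gamma$. This repeats each symbol $q^3$ times. Apply the map of Lemma~\ref{lem:zemor} a large constant number of times, using the base codes just found for $A$. Then keep one point from each coset of $K$. This is a corrector of radius $\Omega(|G|)$ for $A$, and the same construction works for $B$.

For item 2, put $\mult(a,b)(h)=a(hK)\,b(hK')$. This map is local, and its values lie in $C$. Taking $h\in G$ gives $\mult(a,b)_o=a_o\odot b_o$. Item 3 is Lemma~\ref{lem:systematic}, and item 4 is Lemma~\ref{lem:group}(d). The bounds on $|G_r|$ are Lemma~\ref{lem:group}(a). The sets $S$ and the scalars are found by a search of constant size, and the rest of the construction takes polynomial time.
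\end{proof}

\section{Main Theorem -- Computing on a Multiplicative Code System}\label{sec:main}

The next theorem turns any MCS into a fault-tolerant computer. In its statement, $E=J\sqcup S$ is the index set of $A$.

\begin{theorem}[Main]\label{thm:general}
For every family of $(\eta,\ell)$-MCS there are constants $c,W$ with the following property. For every constant $k$ there are $\beta,\gamma>0$ such that, whenever
\[ n\le(k|J|-c)\,s|G|,\qquad N=(k|E|s+W)\,|G|, \]
there are a systematic linear code $\Enc\colon\bits^n\to\bits^N$, decodable from $\beta|G|$ errors in polynomial time, and a graph of bounded degree on the $N$ wires, for which the following holds.

Every $T$-step program $\Pi$ on $n$ wires has a simulation with $O(T\ell\log|G|)$ steps, whose two-bit gates lie on the graph. If the simulation starts within distance $\beta|G|$ of $\Enc(x)$, and at most $\gamma|G|$ wires are flipped after each step, then it ends within distance $\beta|G|$ of $\Enc(\Pi(x))$. The construction takes polynomial time, given the MCS.
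\end{theorem}

The constants $c$ and $W$ do not depend on $k$. This is what makes the space overhead small.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\eps\le1$, and use Theorem~\ref{thm:mcs} with $\eta=\eps/4$. Let $k_0$ be a large constant. Take the largest $r$ with $k_0|J|s|G_r|\le n$, and then the smallest $k$ with $n\le(k|J|-c)s|G_r|$. Then $k\le q^4k_0+c+1$ and $n=\Theta(|G_r|)$. Moreover,
\[ N\ \le\ \frac{n}{1-\eta}+O(|G_r|)\ \le\ \Bigl(1+\frac\eps3\Bigr)n+O\Bigl(\frac n{k_0}\Bigr), \]
where the hidden constant does not depend on $k_0$. So $N\le(1+\eps)n$ when $k_0$ is large enough.

Apply Theorem~\ref{thm:general} with $\ell=O(\log^2n)$. Only finitely many values of $k$ occur, and the proof below allows any sufficiently small $\beta$, followed by any sufficiently small $\gamma$. So we can choose one pair of constants, measured relative to $n$, that works for all $n$.
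\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $L_A,Q_A$ be the matrices that define $A$. The \emph{memory code} is the mirror image of $A$. It consists of column vectors:
\[ M=\{x\in R^E:x^*\in A\}=\{(u,y)\in R^J\times R^S\ :\ y=L_A^*u+Q_A^*y\}. \]
It is closed under addition and under \emph{right} multiplication by $R$, and it is systematic on $J$. The map $x\mapsto x^*$ only permutes symbols, so $M$ has a corrector of radius $\Omega(|G|)$.

The machine has $k$ \emph{memory blocks}, each holding a word of $M$. It also has a \emph{workspace} of $W|G|$ wires. One part of the workspace holds $O(1)$ temporary words, and the other part supplies the scratch wires for Fact~\ref{fact:local}.

The entries $x_j\in R$, $j\in J$, of the memory blocks are the $k|J|$ \emph{registers}. An even number of them, all but at most $c$, are data registers. The others are auxiliary. To compute $\Enc(x)$, write $x$ into the bits of the data registers and pad with zeros. Set the auxiliary registers and the workspace to zero, and complete each block to a word of $M$. This code is linear and systematic.

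We describe the simulation at three levels. At the top level are \emph{instructions}. For registers $u,v,w$, not necessarily distinct, they are:
\begin{itemize}
\item[(I1)] $u\leftarrow u+v\odot w$;
\item[(I2)] $u\leftarrow u+vg$, for a prescribed $g\in G$;
\item[(I3)] $u\leftarrow u+f$, for a prescribed $f\in R$.
\end{itemize}

\begin{claim}\label{claim:program}
One step of $\Pi$ can be performed on the data registers by $O(\log|G|)$ instructions, which leave the auxiliary registers equal to zero.
\end{claim}

At the middle level are moves. A state of the machine is \emph{valid} if every memory block is in $M$, every temporary word is in one of $A,B,C,M$, and the rest of the workspace is zero. The positions and the codes of the temporary words are fixed in advance for each point of the simulation. A \emph{move} is a local map that involves only the temporary words and at most one memory block.

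\begin{claim}\label{claim:instruction}
Each instruction can be performed by $O(\ell)$ moves that pass through valid states only, beginning and ending with an empty workspace. The moves come from a fixed list of $O(1)$ maps, except that a move may add an arbitrary prescribed word to a memory block.
\end{claim}

At the bottom level are the physical steps.

\begin{claim}\label{claim:noise}
For every sufficiently small $\beta>0$ there is $\gamma>0$ such that each of these moves can be implemented by $O(1)$ steps, with the following guarantee. Suppose that the move takes a valid state $X$ to a valid state $X'$. If the implementation starts within distance $\beta|G|$ of $X$, and at most $\gamma|G|$ wires are flipped after each step, then it ends within distance $\beta|G|$ of $X'$.
\end{claim}

Assume the three claims. The first two give a sequence of $O(T\ell\log|G|)$ moves that does not depend on $x$. It leads from $\Enc(x)$ to $\Enc(\Pi(x))$ through valid states. By the third claim and induction, the noisy machine is within distance $\beta|G|$ of this sequence after every move.

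The implementations use only $O(1)$ different patterns of gate positions, so all the two-bit gates lie on one graph of bounded degree. Finally, a word within distance $\beta|G|$ of $\Enc(x)$ is decoded by applying the corrector of $M$ to each block $O(\log|G|)$ times.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:instruction}]
We use two procedures. They move a single register between the memory code and a left code.

\medskip\noindent\emph{Reading.} Let $x\in M$, let $j\in J$, and let $Z\in\{A,B\}$. We produce a word $z\in Z$ with $z_o=x_j$. Let $J_Z,S_Z,L,Q$ be the data that define $Z$, and let $L_o$ be row $o$ of $L$. Define matrices $Y_i\in R^{E\times S_Z}$ by
\[ Y_0=0,\qquad Y_{i+1}=xL_o+Y_iQ . \]
Each column of $Y_{i+1}$ is a sum of right multiples of $x$ and of the columns of $Y_i$. By induction, \emph{every column of every $Y_i$ is a word of $M$}. We keep these columns as temporary words. Since $L_o$ and $Q$ are sparse, each iteration is one move between valid states.

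After $\ell$ iterations, row $j$ of $Y_\ell$ is
\[ y=x_jL_o(1+Q+\dots+Q^{\ell-1}). \]
Let $u\in R^{J_Z}$ have $x_j$ in position $o$ and zeros elsewhere. Then $y=uL+yQ$, so $z=(u,y)$ is a word of $Z$. One more move forms $z$ and erases $Y_\ell$. It only copies and erases symbols, and it leads to a valid state.

\medskip\noindent\emph{Writing.} Let $z\in Z$ for some $Z\in\{A,B,C\}$, and let $j\in J$. We add $z_o$ to register $j$ of a given memory block, and leave the other registers unchanged. Let $p$ be column $j$ of $L_A^*$. Define matrices $Y_i\in R^{S\times E_Z}$ by
\[ Y_0=0,\qquad Y_{i+1}=pz+Q_A^*Y_i . \]
Each row of $Y_{i+1}$ is a sum of left multiples of $z$ and of the rows of $Y_i$. So \emph{every row of every $Y_i$ is a word of $Z$}. We keep these rows as temporary words, and again each iteration is one move between valid states.

Since $(Q_A^*)^\ell=0$, column $o$ of $Y_\ell$ is the solution $y$ of $y=pz_o+Q_A^*y$. Let $u\in R^J$ have $z_o$ in position $j$ and zeros elsewhere. Then $(u,y)\in M$. One more move adds this word to the memory block and erases $z$ and $Y_\ell$.

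\medskip
For (I1), read $v$ into a word $a\in A$ and read $w$ into a word $b\in B$. Replace them by $\mult(a,b)\in C$, whose entry $o$ is $v\odot w$. Write this word to $u$.

For (I2), copy the block that contains $v$ to the workspace. Express $g$ as a product of at most $\ell$ generators, and multiply the copy on the right by one generator at a time. It stays in $M$, and it ends with $vg$ in place of $v$. Read this entry into $A$, erase the copy, and write to $u$.

For (I3), add to the block of $u$ the word of $M$ that has $f$ in the position of $u$ and zeros in its other registers.

The number of temporary words does not depend on $k$. Apart from the word added in (I3), each move is specified by $O(1)$ choices: a type, a block, an index and a generator.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:program}]
Instruction (I2) with $g=1$ adds one register to another. With $v=u$ it clears $u$. Now let $\varphi_x\colon\F^3\to\F$ be arbitrary functions, one for each $x\in G$. The \emph{pointwise operation}
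\[ u(x)\leftarrow\varphi_x\bigl(v_1(x),v_2(x),v_3(x)\bigr)\qquad(x\in G) \]
takes $O(1)$ instructions and $O(1)$ auxiliary registers. Indeed, each $\varphi_x$ is a polynomial. So the new value of $u$ is a sum of at most $q^3$ terms, each of which is a prescribed element of $R$ multiplied pointwise by powers of $v_1,v_2,v_3$. By Lemma~\ref{lem:benes}, any permutation of the entries of a register takes $O(\log|G|)$ translations and pointwise operations.

Each data register consists of $s$ \emph{planes} of $|G|$ bits. Let $P=O(1)$ be the total number of planes, which is even. The data bits are indexed by $[P]\times G$, and we call $[P]\times\{x\}$ a \emph{column}. Copying a plane to an auxiliary register is a pointwise operation, and so is copying it back. Hence we can permute the bits of a plane with $O(\log|G|)$ instructions. With $O(1)$ instructions we can apply to two planes an arbitrary two-bit gate in each column.

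Next, consider any permutation of $[P]\times G$. Draw an edge from the column where a bit starts to the column where it must end. This bipartite multigraph is $P$-regular, so it is a union of $P$ perfect matchings. Send the bits of the $i$-th matching through plane $i$. The permutation is now a composition of three: one within columns, one within planes, and one within columns. A permutation within columns takes $O(P^2)$ rounds of conditional swaps between two planes. So the whole permutation takes $O(\log|G|)$ instructions.

Finally, regard a step of $\Pi$ as a list of two-bit gates on a partition of all the data bits into pairs, using the identity where nothing is done. Permute the bits so that each pair lies in one column, in two planes $2i-1$ and $2i$. Apply the gates, undo the permutation, and clear the auxiliary registers. The number of auxiliary registers used does not depend on $k$.
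\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:noise}]
Let $\kappa\ge1$ bound the number of bits that one bit can affect in a move. Take $\beta$ so small that $\kappa\beta|G|$ is at most the radius of each of the four correctors.

The implementation first executes the move. It then applies the appropriate corrector $\lceil\log_2(2\kappa)\rceil$ times to each memory block and each temporary word, one word at a time. Last, it resets the unused part of the workspace to zero. Each of these maps involves $O(|G|)$ bits, with a constant that does not depend on $k$. So by Fact~\ref{fact:local}, a workspace of $W|G|$ wires suffices, with $W$ independent of $k$. The number of steps is at most some constant $\tau$, which does depend on $k$.

First suppose that no wires are flipped during these steps. After the move, the words differ from those of $X'$ in at most $\kappa\beta|G|$ bits in total. The correctors reduce this to at most $\beta|G|/2$.

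Now allow flips. There are at most $\tau\gamma|G|$ of them, and each changes at most $2^\tau$ wires of the final state. This applies to every wire, including scratch wires and idle memory blocks. So the final state is within distance $\beta|G|/2+\tau2^\tau\gamma|G|$ of $X'$. Any $\gamma\le\beta/(\tau2^{\tau+1})$ suffices.
\end{proof}

\begin{remark}
Nilpotence is used only for speed. Without it, the multiplications in the reading and writing procedures could be carried out one group element at a time, and every partial sum would still be a codeword. The slowdown would then be polynomial. The tolerance to a constant fraction of faults comes from the fact that left and right multiplication commute.
\end{remark}

\section{Computing at the Singleton Bound}\label{sec:network}

We now derive Theorem~\ref{thm:network}. We spread the wires of Theorem~\ref{thm:main} over the processors as in~\cite{AEL95}. Any attack on an $\alpha$ fraction of the processors then looks like an attack on a very small fraction of the wires.

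\begin{proof}[Proof of Theorem~\ref{thm:network}]
Let $\eps'>0$ be small compared with $\eps$ and $1-2\alpha$. Apply Theorem~\ref{thm:main} with $\eps'$, and assume without loss of generality that $\gamma\le\beta$. Let $\Delta=2^u$ be a large constant, and put
\[ \kappa=\lfloor(1-2\alpha-2\eps')\Delta\rfloor,\qquad m=\lceil N/(\kappa u)\rceil,\qquad b=\Delta u . \]
Divide the $N$ wires into $m$ groups of at most $\kappa u$ wires. Connect the $m$ groups to $m$ processors by a $\Delta$-regular bipartite multigraph with normalized second singular value at most $\lambda$. Powers of an explicit constant-degree expander give such graphs for every $m$, with $\lambda$ as small as we like when $\Delta$ is large enough.

Encode the bits of each group in a Reed--Solomon code of length $\Delta$ and dimension $\kappa$ over $\F_\Delta$. Place one symbol on each edge of the group. A processor holds the $\Delta$ symbols on its edges, which make up $b$ bits. The rate $n/(mb)$ is at least $1-2\alpha-\eps$ when $\eps'$ is small and $\Delta$ and $n$ are large. The input $x$ is encoded by applying this map to $\Enc(x)$.

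The Reed--Solomon code corrects $(\alpha+\eps')\Delta$ errors. Suppose that $\alpha m$ processors are overwritten. Call a group \emph{overloaded} if more than $(\alpha+\eps')\Delta$ of its edges lead to them. By the expander mixing lemma, the fraction $\nu$ of overloaded groups satisfies
\[ (\alpha+\eps')\nu\ \le\ \alpha\nu+\lambda\sqrt{\alpha\nu}, \]
and so $\nu\le(\lambda/\eps')^2$. For small enough $\lambda$, the overloaded groups contain at most $\gamma n$ wires.

Given the values of the processors, let $X\in\bits^N$ be the string obtained by decoding each group to a nearest codeword, with a fixed rule for ties. In one round, the network replaces its state by the encoding of the string that the next step of $\widetilde\Pi$ produces from $X$.

This is a local rule. The new value of a processor depends on the new contents of its $\Delta$ groups. These depend on the old contents of the same wires and of their neighbors in the graph of Theorem~\ref{thm:main}. Those contents are decoded from $O(1)$ processors. The dependence is fixed in advance, and each processor is read by $O(1)$ others. So it defines a network of bounded degree that does not depend on the program.

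After the adversary acts, the new decoded string differs from the output of the step only in the overloaded groups. Thus the decoded strings form a run of $\widetilde\Pi$ that starts within distance $\gamma n\le\beta n$ of $\Enc(x)$ and has at most $\gamma n$ flips after each step. By Theorem~\ref{thm:main}, the last of them is within distance $\beta n$ of $\Enc(\Pi(x))$, and it decodes to $\Pi(x)$.
\end{proof}

\end{document}
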